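# A simple nuclear C\*-algebra with no twisted étale groupoid model, even up to Morita equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable simple unital AH algebra $A$, with a unique tracial state, that is not Morita equivalent to the C\*-algebra of any twisted étale groupoid. No C\*-algebra Morita equivalent to $A$ has a Cartan subalgebra. This answers a question of Buss, Garcia and Pacheco, and shows that $\mathcal Z$-stability cannot be dropped from Li's existence theorem for Cartan subalgebras. The obstruction comes from finite Heisenberg groups. It is carried to the inductive limit by the generalised Sullivan conjecture.

## 1. Introduction

Kumjian [Ku] and Renault [R] showed that a C\*-algebra with a Cartan subalgebra is the C\*-algebra of a twisted étale groupoid. Bice [Bi] isolated the semigroup theory behind this representation. Bice, Clark, Lin and McCormick [BCLM] then characterised twisted étale groupoid C\*-algebras by the existence of a Cartan semigroup. A basic question is which C\*-algebras admit such a representation.

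### Known results

A separable nuclear C\*-algebra with a Cartan subalgebra satisfies the UCT, by Barlak and Li [BL]. Conversely, Li [Li] proved that every separable simple nuclear $\mathcal Z$-stable C\*-algebra satisfying the UCT has a Cartan subalgebra. Evington and Sibbel [ES] showed that one can always find a C\*-diagonal. Cartan subalgebras also exist in many simple nuclear algebras that are not $\mathcal Z$-stable, including a large class of AH algebras [LRa] and Rørdam's algebra with a finite and an infinite projection [KM].

There are three kinds of negative result.

* Li and Renault [LRe] showed that certain homogeneous algebras, and $C_r^*(\mathbb F_2)$, have no Cartan subalgebra. The former are not simple. The latter is not nuclear, and it is a groupoid algebra.
* Buss and Sims [BS] showed that *untwisted* groupoid algebras are isomorphic to their opposites. This obstruction disappears when twists are allowed.
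* Buss, Garcia and Pacheco [BGP1, BGP2] showed that $B(\ell^2)$, and more generally any von Neumann algebra that is not subhomogeneous, is not a reduced twisted groupoid C\*-algebra. These examples are neither separable nor nuclear. They asked whether a separable example exists [BGP1, §6, Question (5)].

To my knowledge this question was open, and no separable simple nuclear C\*-algebra without a Cartan subalgebra was known.

### New results

Call a bounded operator on $\ell^2(I)$ *monomial* if its matrix has at most one nonzero entry in each row and each column. Products and adjoints of monomial operators are monomial. Call a C\*-algebra *monomial* if it is isomorphic to a C\*-algebra generated by monomial operators on some $\ell^2(I)$.

**Theorem A.** *There is a separable simple unital AH algebra $A$ with a unique tracial state such that no C\*-algebra Morita equivalent to $A$ is monomial.*

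**Corollary B.** *Let $B$ be Morita equivalent to $A$, for example $B=A$ or $B=A\otimes\mathcal K$.*

1. *$B$ is not isomorphic to the reduced, the full, or any intermediate C\*-algebra of a twisted étale groupoid with locally compact Hausdorff unit space. The groupoid need not be Hausdorff, effective or second countable.*
2. *$B$ has no regular maximal abelian subalgebra containing an approximate unit. In particular, $B$ has no Cartan subalgebra.*
3. *If $B$ is unital, it is not the full or reduced twisted C\*-algebra of any locally compact Hausdorff groupoid with a Haar system, étale or not.*
4. *If $B$ is unital, it is not generated by a group of unitaries that is amenable as a discrete group.*

Being AH, $A$ is nuclear and satisfies the UCT. So the converse of the Barlak–Li theorem fails for simple algebras, although $A\otimes\mathcal Z$ has a Cartan subalgebra by [Li]. The result does not decide the UCT problem.

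### Method

The algebra is a variant of Villadsen's second construction [V], using tautological bundles of prime rank over Grassmannians. The dimensions of the Grassmannians come from a compactness argument and are not explicit.

In such algebras, topology forces finitely many given elements to have a common finite-dimensional reducing subspace in some representation. This idea goes back to Villadsen and was developed by Elliott, Li and Niu [ELN] and by Toms [To]. But the dimension of that subspace grows with the number of elements, and a groupoid model gives no bound on that number.

We show that monomial elements act on such a subspace in a restricted way, which we call *tame* (§§2–3). Tameness passes from one stage of the inductive system to the previous one under conditions whose number is independent of the number of elements. Section 4 shows that all these conditions can be imposed at once on a topologically large set. A count using the Heisenberg group then gives a contradiction (§6).

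Besides standard facts, we use three theorems.

**(T)** (Tits [Ti].) A subgroup of $GL_n(\mathbb C)$ is either virtually solvable or contains a non-abelian free group.

**(E)** (Kirchberg, Brown.) Let $B\subset B(\mathcal H)$ be a separable unital exact C\*-algebra. Let $\tau$ be a state on $B(\mathcal H)$ with $\tau(bx)=\tau(xb)$ for all $b\in B$ and $x\in B(\mathcal H)$. Then the GNS representation of $\tau|_B$ generates an injective von Neumann algebra. This combines local reflexivity of exact algebras [BO, Chapter 9] with [Br, Theorems 3.2.2 and 4.3.3].

**(S)** (The generalised Sullivan conjecture, proved by Carlsson [C] and Lannes [La], following Miller [M].) Let $\Pi$ be a finite $p$-group, $Y$ a finite $\Pi$-simplicial set, and $E$ a contractible free $\Pi$-simplicial set. Write $\widehat Y=(\mathbb F_p)_\infty Y$ for the Bousfield–Kan completion. Then the natural map
$$\widehat{Y^\Pi}\longrightarrow \operatorname{Map}_\Pi(E,\widehat Y)$$
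is a weak equivalence.

## 2. Tame sets of matrices

Let $V$ be a finite-dimensional Hilbert space. A *block system* on $V$ is an orthogonal decomposition $V=\bigoplus_aV_a$ into nonzero *blocks*, together with possibly empty sets $\mathcal G(b,a)$ of unitaries $V_a\to V_b$. These sets must be closed under composition and inverses, and $\mathcal G(a,a)$ must contain $\mathbb T1_{V_a}$. We identify blocks with their projections, and write $D$ for the span of these projections.

An operator $s$ is *adapted* if there is an injective partial map $\sigma$ on the set of blocks such that:

* $s|_{V_a}$ is a positive multiple of an element of $\mathcal G(\sigma a,a)$ when $\sigma a$ is defined;
* $s|_{V_a}=0$ otherwise.

The adapted operators form a $*$-semigroup containing $D$, and $s^*s\in D$ for each of them.

A block system is *tame* if every group $\mathcal G(a,a)$ is virtually solvable. A set $T\subset\operatorname{End}V$ is *tame* if all its elements are adapted to a single tame block system.

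**Lemma 2.1.** *Let $S\subset\operatorname{End}V$ be a unital $*$-semigroup in which the elements $s^*s$ commute, and let $D$ be the algebra they generate. Take the minimal projections of $D$ as blocks. Let $\mathcal G(b,a)$ consist of the unitaries $V_a\to V_b$ of the form $\lambda s|_{V_a}$, with $\lambda\in\mathbb C$ and $s\in S$. This is a block system to which $S$ is adapted.*

We call it the *canonical* block system of $S$.

*Proof.* For $s,t\in S$ we have $s(t^*t)s^*\in D$. For $d,d'\in D$,
$$(sds^*)(sd's^*)=(ss^*)(sdd's^*).$$
Multiplying by the generalised inverse of $ss^*$, which lies in $D$, we obtain $sDs^*\subset D$ by induction. Likewise $s^*Ds\subset D$.

Let $a$ be a block with $sa\ne0$. Then $v=sa/\|sa\|$ is a partial isometry with $v^*v=a$ and $b:=vv^*\in D$. Since $v^*Dv\subset\mathbb Ca$, the projection $b$ is minimal. Distinct blocks $a,a'$ have orthogonal images, because $as^*sa'=0$. Finally, $v^*$ is a multiple of $s^*b$, so $\mathcal G$ is closed under inverses. It is clearly closed under composition. ∎

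Call a unitary $u$ *small* if $\|u-1\|<1/2$. Commuting projections at distance less than $1$ are equal. Hence:

$$\text{if $u$ is small and a projection $q$ commutes with $uqu^*$, then $uqu^*=q$.}\tag{2.1}$$

The next lemma is the classical argument from Frobenius's proof of Jordan's theorem.

**Lemma 2.2.** *The small elements of a virtually solvable subgroup of $U(V)$ commute.*

*Proof.* Let $K$ be the closure of the subgroup. Its identity component $K^0$ is a torus. Let $g,h\in K$ be small. Conjugation by $g$ permutes the minimal projections of the algebra spanned by $K^0$. By (2.1), $g$ commutes with $K^0$.

Put $h_0=h$ and $h_{i+1}=gh_ig^{-1}h_i^{-1}$. Then $\|h_{i+1}-1\|\le2\|g-1\|\|h_i-1\|$. So all $h_i$ are small and $h_i\to1$. Eventually $h_i\in K^0$, and then $h_{i+1}=1$.

Suppose $h_{i+2}=1$. Then $g$ commutes with $h_{i+1}$, and hence with $h_igh_i^{-1}$. Applying (2.1) to $h_i$ and the spectral projections of $g$ gives $h_{i+1}=1$. Descending induction gives $h_1=1$. ∎

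**Lemma 2.3.** *There is an integer $N\ge2$, depending only on $n=\dim V$, such that every tame set is adapted to a tame block system with the following properties.*

1. *$s^N\in D$ for every adapted $s$.*
2. *Every small adapted unitary lies in $D$.*

*Proof.* Among the tame block systems to which the set is adapted, choose one with the most blocks. Let $C_a\subset\operatorname{End}V_a$ be the $*$-algebra generated by the small elements of $\mathcal G(a,a)$. It is commutative by Lemma 2.2, and $gC_ag^{-1}=C_b$ for $g\in\mathcal G(b,a)$.

Split each $V_a$ by the minimal projections of $C_a$, and restrict the elements of $\mathcal G$ to the pieces. The new block system is tame, since its groups are quotients of subgroups of the old ones. Adapted operators remain adapted. By maximality, $C_a=\mathbb C1$ for all $a$.

Thus elements of distinct cosets of $\mathbb T$ in $\mathcal G(a,a)$ are at distance at least $1/2$. By compactness of unitary groups, $|\mathcal G(a,a)/\mathbb T|\le J$ for some $J$ depending only on $n$. If $s$ is adapted, then $s^{n!}$ is block diagonal. So (1) holds with $N=2\,n!\,J!$.

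A small adapted unitary preserves every block by (2.1). Its restrictions to the blocks are small, hence scalar. This proves (2). ∎

Let $\mathcal P(V)$ be the finite-dimensional space of real polynomial functions $\operatorname{End}V\to\mathbb R$ of degree at most $N$. The group $U(V)$ acts on its dual by $g\cdot\mathrm{ev}_x=\mathrm{ev}_{gxg^{-1}}$. For $T\subset\operatorname{End}V$, put
$$W(T)=\operatorname{span}\{\mathrm{ev}_s: s\text{ lies in the unital $*$-semigroup generated by }T\}\subset\mathcal P(V)^*.$$
The ambient space $\mathcal P(V)^*$ does not depend on the size of $T$.

**Proposition 2.4 (descent).** *Let $T$ be tame, and let $\Pi\subset U(V)$ be a finite group leaving $W(T)$ invariant. Suppose that $\Pi$ contains $P+\zeta(1-P)$, where $P$ is a projection and $0<|\zeta-1|<1/2$. Then $T\cup\Pi\cup\{P\}$ is tame, and $PTP$ is tame in $\operatorname{End}(PV)$.*

*Proof.* Let $S$ be the unital $*$-semigroup generated by $T$, and put
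$$\widetilde S=\{x:\mathrm{ev}_x\in W(T)\}.$$
This is the common zero set of the members of $\mathcal P(V)$ that vanish on $S$. The space $\mathcal P(V)$ is stable under composition with the adjoint, and with left or right multiplication by a fixed operator. So $\widetilde S$ is self-adjoint, $S\widetilde S\subset\widetilde S$, and then $\widetilde S\widetilde S\subset\widetilde S$. By hypothesis, $\Pi$ normalises $\widetilde S$.

The identities
$$[x^*x,y^*y]=0,\qquad[x^N,y^N]=0$$
hold for $x,y\in S$ by Lemma 2.3. They have degree at most $N$ in each variable, so they hold for $x,y\in\widetilde S$.

Consider the unital $*$-semigroup $S'=\widetilde S\,\Pi$. For $x\in\widetilde S$ and $g\in\Pi$, we have $(xg)^*(xg)=y^*y$ with $y=g^{-1}xg\in\widetilde S$. So Lemma 2.1 applies to $S'$. Also $(xg)^{|\Pi|}\in\widetilde S$, so the $N|\Pi|$-th powers of elements of $S'$ commute. The same is then true in each group of the canonical block system of $S'$. These groups therefore contain no non-abelian free subgroup, and $S'$ is tame by (T).

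Apply Lemma 2.3 to $S'$. In the resulting block system, the small unitary $P+\zeta(1-P)$ lies in $D$. Hence $P\in D$, which proves the first assertion. Restricting to the blocks under $P$ proves the second. ∎

## 3. Monomial operators in exact C\*-algebras

Call a subset $S$ of a C\*-algebra *locally tame* if $\rho(F)$ is tame for every finite $F\subset S$ and every finite-dimensional representation $\rho$ of $C^*(F)$.

**Proposition 3.1.** *The set of monomial operators in an exact C\*-subalgebra of $B(\ell^2(I))$ is locally tame.*

*Proof.* Take $F$ and $\rho$ as in the definition. The null space of $\rho$ can be treated as one extra block. So we may assume that $\rho$ is a unital representation of $C^*(1,F)$.

Let $S$ be the $*$-semigroup generated by $F$ and $\mathbb C1$. Each $s^*s$ with $s\in S$ is diagonal, so $\rho(S)$ has a canonical block system. Suppose that one of its groups $\mathcal G(a,a)$ is not virtually solvable.

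*Step 1: a free group with connected closure.* Consider the pairs $(\Theta,U)$ in which $\Theta\le\mathcal G(a,a)$, the subspace $U\subset V_a$ is $\Theta$-invariant, and $\Theta|_U$ is not virtually solvable. Let $K$ be the closure of $\Theta|_U$. Choose a pair that minimises $(\dim U,\dim K,|K/K^0|)$ lexicographically.

Then $K$ is irreducible on $U$ and connected. By (T), $\Theta|_U$ contains free generators $g_1,g_2$ of a free group. By minimality, this free group is dense in $K$. Since it has trivial centre, none of its nontrivial elements is scalar.

Choose $s_1,s_2\in S$ such that $U$ reduces $\rho(s_i)$ and $\rho(s_i)|_U=g_i$. The algebra $B=C^*(1,s_1,s_2)$ is exact. By Arveson's theorem, its representation on $U$ extends to a unital completely positive map
$$\Phi:B(\ell^2(I))\to\operatorname{End}U,$$
which has $B$ in its multiplicative domain.

*Step 2: a central state.* Let $\Delta$ be the diagonal expectation onto $\ell^\infty(I)$. Put $\tau=\operatorname{tr}\circ\Phi\circ\Delta$, where $\operatorname{tr}$ is the normalised trace.

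Let $s\in\{s_1,s_2,s_1^*,s_2^*\}$. Since $s$ is monomial, $\Delta(sxs^*)=s\Delta(x)s^*$. Since $\Phi(s)$ is unitary, it follows that $\tau(sxs^*)=\tau(x)$ for all $x$. Also $\tau((1-s^*s)^2)=0$. By Cauchy–Schwarz,
$$\tau(sx)=\tau(s^*sxs)=\tau(xs).$$
Thus $\tau$ satisfies the hypothesis of (E). Moreover, $s_1$ and $s_2$ become unitaries in the GNS representation of $\tau|_B$.

*Step 3: an invariant measure.* Write $\ell^\infty(I)=C(\beta I)$, and let $\mu$ be the probability measure given by $\tau$. By the Radon–Nikodym theorem,
$$\Phi(f)=\int fh\,d\mu\qquad(f\in C(\beta I)),$$
where $h$ is a measurable function with values in the positive operators on $U$ of normalised trace one.

For $s$ as above, $s^*s=ss^*=1$ almost everywhere. So $f\mapsto sfs^*$ induces a $\mu$-preserving automorphism $\alpha_s$ of $L^\infty(\mu)$, with inverse $\alpha_{s^*}$. The identity $\Phi(sfs^*)=\Phi(s)\Phi(f)\Phi(s)^*$ gives
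$$\alpha_s^{-1}(h)=\Phi(s)h\Phi(s)^*.$$
The distribution of $h$ is therefore invariant under conjugation by $g_1$ and $g_2$, and hence by $K$.

Let $U'\subsetneq U$ be a subspace and let $0\ne\xi\in U$. By irreducibility, $\{g\in K:g\xi\in U'\}$ is a proper real-analytic subset of the connected group $K$. So it is Haar null. By Fubini's theorem,
$$\mu\{\operatorname{ran}h\subset U'\}=0.\tag{3.1}$$

*Step 4: the trace is the regular trace.* Let $w$ be a nonempty reduced word in $s_1,s_2$ and their adjoints. Then $\Phi(w)$ is a non-scalar unitary. Let $q\in\ell^\infty(I)$ be the support projection of $\Delta(w)$. As $w$ is monomial, $wq=\Delta(w)$. Hence $\Phi(w)\Phi(qf)=\Phi(\Delta(w)f)$ for all $f\in\ell^\infty(I)$, and so
$$\Phi(w)h=\Delta(w)h\quad\text{almost everywhere on }\{q=1\}.$$
On this set, the range of $h$ lies in one of the finitely many eigenspaces of $\Phi(w)$, all of which are proper. By (3.1), $\mu\{q=1\}=0$. Thus $\tau(w)=0$.

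The GNS representation of $\tau|_B$ therefore generates the free group factor on two generators. This factor is not injective, contradicting (E). ∎

## 4. A Borsuk–Ulam theorem

### Heisenberg groups

Let $p$ be an odd prime and $\zeta=e^{2\pi i/p}$. Let $\Gamma_p\subset SU(p)$ be generated by the shift $\mathsf X\delta_t=\delta_{t+1}$ and the clock $\mathsf Z\delta_t=\zeta^t\delta_t$. This group has order $p^3$ and is irreducible on $\mathbb C^p$. Its centre is the group $\mu_p$ of scalar $p$-th roots of unity, and $\Gamma_p/\mu_p\cong\mathbb F_p^2$.

Let $\mathcal L_p$ be the set of the $p+1$ subgroups strictly between $\mu_p$ and $\Gamma_p$. Let $Q_p$ be the normaliser of $\Gamma_p$ in $SU(p)$, which is finite by Schur's lemma.

The group $Q_p$ acts transitively on $\mathcal L_p$. Indeed, it contains a scalar multiple of $\operatorname{diag}(\zeta^{t^2})$, which fixes $\mathsf Z$ and conjugates $\mathsf X$ to $\zeta\mathsf X\mathsf Z^2$. It also contains a scalar multiple of the Fourier matrix, which exchanges $\langle\mathsf X\rangle$ and $\langle\mathsf Z\rangle$.

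Put
$$\Lambda_p=\{\text{non-constant functions }\mathcal L_p\to\{0,1,\dots,p^2\}\}.$$
On this finite set, $\Gamma_p$ acts trivially and $Q_p$ has no fixed point.

### Statement

Fix odd primes $p_1,p_2,\dots$, and put $G_l=U(p_1)\times\dots\times U(p_l)$. Given $d_l>p_l$, let $E_l$ be the Stiefel manifold of complex $p_l\times d_l$ matrices with orthonormal rows. It is $2(d_l-p_l)$-connected. The group $U(p_l)$ acts freely on it, and the quotient is a Grassmannian.

For $j\le l$, define a $p_j$-group $\Pi_{j,l}\subset U(p_l)$ by
$$\Pi_{j,j}=\Gamma_{p_j},\qquad\Pi_{j,l}=\mu_{p_j}\cdot1\quad(l>j).$$
Put
$$H_{j,l}=Q_{p_j}\times\prod_{j<i\le l}\Pi_{j,i}\subset G_l,\qquad H_j=Q_{p_j}\times\prod_{i>j}\Pi_{j,i},\qquad\Omega_j=\prod_{l\ge j}E_l.$$
Then $\Pi_{j,l}$ is normal in $H_{j,l}$. The compact group $H_j$ acts on $\Omega_j$. It acts on $\Lambda_{p_j}$ through $Q_{p_j}$, and on any representation of $G_l$ through $H_{j,l}$.

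**Theorem 4.1.** *For each $l\ge1$, let $\mathcal W_l$ be a finite-dimensional real representation of $G_l$. One can choose $(d_l)$ so that the following holds for every $j\ge1$.*

*For each $l\ge j$, let $\mathcal F_l$ be any set of continuous $H_j$-maps $\Omega_j\to\mathcal W_l$, and put $W_l(z)=\operatorname{span}\{v(z):v\in\mathcal F_l\}$. Then there is a closed $H_j$-invariant set $Z\subset\Omega_j$ such that:*

1. *$W_l(z)$ is $\Pi_{j,l}$-invariant for all $z\in Z$ and all $l\ge j$;*
2. *there is no continuous $H_j$-map $Z\to\Lambda_{p_j}$.*

### Two facts about completions

Recall from [BK, Chapter I] that $\widehat Y$ is the totalisation of a cosimplicial simplicial set. Its terms are obtained from $Y$ by iterating the functor that takes formal $\mathbb F_p$-linear combinations of simplices with coefficient sum one. The completion is functorial and is a Kan complex. There is a natural map $Y\to\widehat Y$, which is an isomorphism when $Y$ is a finite discrete set.

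Let $H$ be a finite group.

**(F1)** *Let $Y$ be a nonempty finite $H$-simplicial set. Let $X$ be an increasing union of $H$-simplicial sets $X_n$. If every $X_n$ has an $H$-map to $\widehat Y$, then so does $X$.*

Indeed, every term of the cosimplicial resolution is finite in each degree. So each $\widehat Y_n$ is a closed subset of a product of finite sets, and the simplicial operators and the $H$-action are continuous. In the compact space $\prod_{\sigma\in X}\widehat Y_{\dim\sigma}$, the points that define an $H$-map on $X_n$ form a nonempty closed set. These sets decrease, so they have a common point.

**(F2)** *Let $X$ be a free $H$-simplicial set. Let $K\to K'$ be an $H$-map of Kan complexes that is a weak equivalence of the underlying simplicial sets. If there is an $H$-map $X\to K'$, then there is an $H$-map $X\to K$.*

This is standard. Free objects are cofibrant in the model structure on $H$-simplicial sets whose weak equivalences and fibrations are the underlying ones.

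### Proof of Theorem 4.1

Give $\mathcal W_l$ an invariant inner product, and put
$$R_l=(\operatorname{End}\mathcal W_l)^{\oplus(1+\dim\mathcal W_l)}.$$
Let $R_{j,l}\subset R_l$ be the orthogonal complement of the $\Pi_{j,l}$-fixed vectors. It is a representation of $H_{j,l}$. Form the join with the unit spheres
$$Y_{j,l}=\Lambda_{p_j}*S(R_{j,j})*\dots*S(R_{j,l}).$$
Triangulate the spheres equivariantly, and regard $Y_{j,l}$ as a finite $H_{j,l}$-simplicial set by barycentric subdivision. By construction,
$$Y_{j,j}^{\Pi_{j,j}}=\Lambda_{p_j},\qquad Y_{j,l}^{\Pi_{j,l}}=Y_{j,l-1}\quad(l>j).\tag{4.1}$$

*Step 1: finite obstructions.* Fix $j$, and complete at $p=p_j$. Write $EH$ for the standard contractible free $H$-simplicial set. We claim that there are finite skeleta $X_{j,j}\subset EQ_p$ and $X_{j,l}\subset E\Pi_{j,l}$, for $l>j$, such that for no $l\ge j$ is there an $H_{j,l}$-map
$$X_{j,j}\times\dots\times X_{j,l}\longrightarrow\widehat Y_{j,l}.\tag{4.2}$$

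By (S) and (4.1), there is a $Q_p$-equivariant bijection
$$\Lambda_p\cong\pi_0\operatorname{Map}_{\Gamma_p}(EQ_p,\widehat Y_{j,j}).$$
A $Q_p$-map $EQ_p\to\widehat Y_{j,j}$ would be a $Q_p$-fixed vertex of this mapping space. It would give a fixed point of $\Lambda_p$, and there is none. Now (F1) supplies $X_{j,j}$.

Suppose $X=X_{j,j}\times\dots\times X_{j,l-1}$ has been chosen, and write $\Pi=\Pi_{j,l}$. An $H_{j,l}$-map $X\times E\Pi\to\widehat Y_{j,l}$ is the same as an $H_{j,l-1}$-map
$$X\to\operatorname{Map}_\Pi(E\Pi,\widehat Y_{j,l}).$$
By (S), (4.1) and (F2), it would give an $H_{j,l-1}$-map $X\to\widehat Y_{j,l-1}$. There is none, so (F1) supplies $X_{j,l}$. This proves the claim.

*Step 2: the choice of $d_l$.* Choose $d_l$ so that $2(d_l-p_l)>\dim X_{j,l}$ for each of the finitely many $j\le l$. The action on $X_{j,l}$ is free, so one can construct an equivariant map $|X_{j,l}|\to E_l$ one orbit of cells at a time. It follows that

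$$\text{there is no continuous $H_{j,l}$-map }E_j\times\dots\times E_l\to|Y_{j,l}|.\tag{4.3}$$

Indeed, such a map would give an equivariant map $X_{j,j}\times\dots\times X_{j,l}\to\operatorname{Sing}|\widehat Y_{j,l}|$. By (F2), this would give a map (4.2).

*Step 3: the set $Z$.* Fix $j$, the sets $\mathcal F_l$, and an invariant metric on $\Omega_j$. For $l\ge j$ and $t\le\dim\mathcal W_l$, the set
$$C_{l,t}=\{z:\dim W_l(z)\le t\}$$
is closed and invariant. The orthogonal projection $\operatorname{pr}_{W_l(z)}$ is continuous on $C_{l,t}\setminus C_{l,t-1}$. Therefore, for $t\ge0$,
$$z\longmapsto\operatorname{dist}(z,C_{l,t-1})\operatorname{pr}_{W_l(z)}$$
is continuous and equivariant on $C_{l,t}$. Here the distance to the empty set is taken to be $1$. Extend this map to $\Omega_j$ by Tietze's theorem, and average over $H_j$.

As $t$ varies, these extensions form a continuous $H_j$-map $f_l:\Omega_j\to R_l$. At every $z$, some coordinate of $f_l(z)$ is a positive multiple of $\operatorname{pr}_{W_l(z)}$. Let $f_l'$ be the component of $f_l$ in $R_{j,l}$, and put
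$$Z=\{z:f_l'(z)=0\text{ for all }l\ge j\}.$$
This set is closed and invariant. For $z\in Z$, the vector $f_l(z)$ is $\Pi_{j,l}$-fixed. This proves (1).

*Step 4: proof of (2).* Suppose $r:Z\to\Lambda_{p_j}$ is continuous and equivariant. Its fibres are finitely many disjoint compact sets. So $r$ extends continuously and equivariantly to a small metric neighbourhood $O$ of $Z$. Choose an invariant continuous function $\chi:\Omega_j\to[0,1]$ that is supported in $O$ and equals $1$ on $Z$. (If $Z$ is empty, take $\chi=0$.)

By compactness, there is $l$ such that $\chi,f_j',\dots,f_l'$ have no common zero. In join coordinates, consider
$$z\longmapsto\frac{1}{\chi(z)+\sum_{i=j}^l\|f_i'(z)\|}\left(\chi(z)\,r(z)+\sum_{i=j}^l\|f_i'(z)\|\,\frac{f_i'(z)}{\|f_i'(z)\|}\right),$$
where terms with coefficient zero are omitted. This is a continuous $H_j$-map $\Omega_j\to|Y_{j,l}|$. Fixing all coordinates beyond the $l$-th contradicts (4.3). ∎

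## 5. The algebra

Put $n_0=1$. Recursively choose primes $p_l$ and integers $n_l$ with
$$p_l\ge13,\qquad p_l>l\,n_{l-1},\qquad n_l=(p_l+1)n_{l-1}.$$
The first condition ensures that $|e^{2\pi i/p_l}-1|<2\pi/13<1/2$.

Define unitary representations $V_l$ of $G_l$, of dimension $n_l$, by
$$V_0=\mathbb C,\qquad V_l=V_{l-1}\oplus(V_{l-1}\otimes\mathbb C^{p_l}).$$
Here $(g,u)\in G_{l-1}\times U(p_l)$ acts as $g\oplus(1\otimes u)$. Write $V_l^k=\mathbb C^k\otimes V_l$. Choose $(d_l)$ by applying Theorem 4.1 to
$$\mathcal W_l=\bigoplus_{k=1}^l\Big(\mathcal P(V_l^k)^*\oplus\mathbb R\oplus(\operatorname{End}V_l^k)^{\oplus l}\Big),\tag{5.1}$$
where $\mathbb R$ is the trivial representation. These representations do not depend on $(d_l)$.

Let $\Omega=\prod_{l\ge1}E_l$. Let $A_l$ be the algebra of continuous functions $f:\Omega\to\operatorname{End}V_l$ that depend only on the first $l$ coordinates and satisfy $f(gz)=gf(z)g^*$ for $g\in G_l$. This is the endomorphism algebra of a vector bundle of rank $n_l$ over a product of $l$ Grassmannians.

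Choose a sequence $(y_l)$ in $\Omega$ all of whose tails are dense. Define unital embeddings
$$\varphi_l:A_{l-1}\to A_l,\qquad\varphi_l(f)(z)=f(z)\oplus(f(y_l)\otimes1_{p_l}),$$
and put
$$A=\varinjlim(A_l,\varphi_l).$$
This is a separable unital AH algebra.

If $0\ne f\in A_i$, then $f(y_l)\ne0$ for some $l>i$. The image of $f$ in $A_l$ then vanishes nowhere, so it is full. Hence $A$ is simple.

The image of $f\in A_i$ in $A_l$ is the direct sum of $f(z)$ and a constant matrix. So its normalised traces at any two points differ by at most $2\|f\|n_i/n_l$. Every tracial state of $A_l$ is an average of normalised traces at points. Hence $A$ has exactly one tracial state.

Let $V_\infty$ be the Hilbert space completion of $\bigcup_lV_l$. For $z\in\Omega$, the evaluations at $z$ are compatible with the connecting maps. They define a representation $\pi_z$ of $M_k(A)$ on $\mathbb C^k\otimes V_\infty$. Let $P_l$ be the projection onto $V_l^k$, and for $s\in M_k(A)$ put
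$$s_l(z)=P_l\pi_z(s)P_l\in\operatorname{End}V_l^k.$$
The function $s_l$ is continuous and equivariant for $\prod_iU(p_i)$. This is clear when $s$ comes from a finite stage, and it follows in general by uniform approximation. For a set $F$, write $F_l(z)=\{s_l(z):s\in F\}$.

## 6. The obstruction

**Theorem 6.1.** *Let $e\in M_k(A)$ be a nonzero projection. There is no locally tame set $S\subset M_k(A)$ whose closed linear span contains $eM_k(A)e$.*

*Proof.* Suppose that $S$ is such a set. We may assume that it is closed under adjoints and nonzero scalar multiples. After a unitary conjugation, we may also assume that $e$ comes from a finite stage.

**Step 1: choices.** Choose $s^1,\dots,s^t\in S$ with
$$\Big\|e-\sum_{\nu=1}^ts^\nu\Big\|<\frac1{20}.\tag{6.1}$$
Choose $j\ge k$ so large that $e\in M_k(A_{j-1})$ and each $s^\nu$ is within $1/(40t)$ of $M_k(A_{j-1})$. Write
$$p=p_j,\quad\zeta=e^{2\pi i/p},\quad\Gamma=\Gamma_p,\quad P=P_{j-1},\quad\kappa=\operatorname{rank}P=kn_{j-1}.$$
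Then $\kappa<p$.

Fix the first $j-1$ coordinates, and so regard $\Omega_j$ as a subset of $\Omega$. On $\Omega_j$, the projection $e_j(z)$ is a constant $\bar e$ that commutes with $P$. Since $\Omega$ is connected, $e\in M_k(A_{j-1})$ has constant rank $\varrho$, with $1\le\varrho\le\kappa$. Thus $\bar eP\ne0$, and
$$e':=\bar e(1-P)=e(y_j)\otimes1_p$$
has rank $\varrho p$. Here $1$ denotes the identity of $V_j^k$.

The images in $\operatorname{End}V_j^k$ of elements of $M_k(A_{j-1})$ commute with the action of $U(p)$. Hence
$$\|[s_j^\nu(z),\gamma]\|<\frac1{20t}\qquad(\nu\le t,\ \gamma\in\Gamma,\ z\in\Omega_j).\tag{6.2}$$

For each $z$, the map $s\mapsto s_j(z)$ takes $eM_k(A_j)e$ onto $\bar e(\operatorname{End}V_j^k)\bar e$. The unit ball of this corner and the space $\Omega_j$ are compact. We can therefore extend our list to a self-adjoint set $F=\{s^1,\dots,s^m\}\subset S$ such that, for every $z\in\Omega_j$,

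$$\text{every contraction in $\bar e(\operatorname{End}V_j^k)\bar e$ is within $1/2$ of $\operatorname{span}F_j(z)$.}\tag{6.3}$$

Repeating elements if necessary, assume $m>j$.

**Step 2: descent to stage $j$.** Using the $k$-th summand of (5.1), define subspaces $W_l(z)\subset\mathcal W_l$ as follows.

* For $l>m$, let $W_l(z)$ be the line spanned by $(1,s_l^1(z),\dots,s_l^m(z),0,\dots,0)$ in $\mathbb R\oplus(\operatorname{End}V_l^k)^{\oplus l}$.
* For $j\le l\le m$, let $W_l(z)=W(F_l(z))\subset\mathcal P(V_l^k)^*$.

Both families are spanned by the values of continuous equivariant maps. In the second case, these maps are the evaluations at words in $s_l^1(z),\dots,s_l^m(z)$. Let $Z\subset\Omega_j$ be given by Theorem 4.1, and fix $z\in Z$.

For each $l\ge j$, the group $\Pi_{j,l}$ contains the scalar $\zeta\in U(p_l)$. This scalar acts on $V_l^k$ as
$$P_{l-1}+\zeta(P_l-P_{l-1}).$$

Let $l>m$. The line $W_l(z)$ is $\Pi_{j,l}$-invariant. Its spanning vector has first coordinate $1$, so that vector is fixed. Hence $F_l(z)$ commutes with $P_{l-1}$, and
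$$(P_l-P_{l-1})\pi_z(s)P_m=0\qquad(s\in F,\ l>m).$$
Since $F$ is self-adjoint, $V_m^k$ reduces $\pi_z(C^*(F))$. By local tameness, $F_m(z)$ is tame.

Now apply Proposition 2.4 successively for $l=m,m-1,\dots,j+1$. Since $F_{l-1}(z)=P_{l-1}F_l(z)P_{l-1}$, we find that $F_j(z)$ is tame. One more application, with $\Pi=\Gamma$, shows that
$$F_j(z)\cup\Gamma\cup\{P\}\ \text{ is tame for every }z\in Z.$$

From now on we work in $V_j^k$. For $z\in Z$, we use the canonical block system of the unital $*$-semigroup generated by this set. Let $D(z)$ be the span of its blocks. It contains $P=P^*P$.

We will construct a continuous $H_j$-map $Z\to\Lambda_p$, contradicting Theorem 4.1.

**Step 3: stabilisers of blocks.** The group $\Gamma$ permutes the blocks. Each block lies under $P$ or under $1-P$.

Blocks under $P$ are fixed by $\Gamma$. Blocks under $1-P$ are fixed by the centre of $\Gamma$. They cannot have orbits of size $p^2$, because $\operatorname{rank}(1-P)=\kappa p<p^2$. So the stabiliser of each block belongs to $\mathcal L_p\cup\{\Gamma\}$.

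For $L\in\mathcal L_p\cup\{\Gamma\}$, let $q_L=q_L(z)$ be the sum of the blocks with stabiliser $L$. We claim that
$$\|q_\Gamma e'q_\Gamma\|\le\tfrac14.\tag{6.4}$$

Let $c$ be the sum of the blocks of rank at most $\kappa$. Then $c\ge P$. Also $c$ commutes with every adapted operator, because adapted operators only connect blocks of equal rank.

Fix a unit vector $\xi$ in the range of $\bar eP$. Let $\eta$ be any unit vector in the range of $\bar e$. By (6.3), there is $b\in\operatorname{span}F_j(z)$ with $\|\eta-b\xi\|\le1/2$. Since $(1-c)b\xi=0$, we obtain $\|(1-c)\eta\|\le1/2$. Thus $\|(1-c)\bar e\|\le1/2$.

The representation of $\Gamma$ on the range of $1-P$ is a multiple of the irreducible representation $\mathbb C^p$. So a $\Gamma$-invariant block under $1-P$ has rank at least $p>\kappa$. Hence $q_\Gamma(1-P)\le1-c$. This gives $\|q_\Gamma e'\|\le1/2$, which proves (6.4).

**Step 4: the projection $e'$ almost splits by stabilisers.** Let $s=s_j^\nu(z)$ with $\nu\le t$. Suppose that $s$ maps a block $a$ onto a block $b$, and that $\|sa\|\ge1/(20t)$. We show that $a$ and $b$ have the same stabiliser.

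Suppose $\gamma\in\Gamma$ fixes $a$ but not $b$. For a unit vector $\xi$ in the block $a$, the vectors $s\gamma\xi$ and $\gamma s\xi$ lie in different blocks, and each has norm $\|sa\|$. This contradicts (6.2). The same argument applied to $s^*$ gives the reverse inclusion of stabilisers.

Set $s$ equal to zero on all blocks $a$ with $\|sa\|<1/(20t)$. As $s$ is adapted, this changes it by less than $1/(20t)$ in norm. The resulting operator commutes with every $q_L$. By (6.1), $\bar e$ is within $1/10$ of an operator that commutes with every $q_L$. Therefore
$$\Big\|\bar e-\sum_{L\in\mathcal L_p\cup\{\Gamma\}}q_L\bar eq_L\Big\|\le\frac15.$$
Multiply by $1-P$, which commutes with $\bar e$ and with each $q_L$. Using (6.4), we get
$$\Big\|e'-\sum_{L\in\mathcal L_p}q_Le'q_L\Big\|\le\frac15+\frac14<\frac12.\tag{6.5}$$

For $L\in\mathcal L_p$, let $r_L(z)$ be the number of eigenvalues of $q_L(z)e'q_L(z)$ greater than $1/2$, counted with multiplicity. The operator $e'q_L(z)e'$ gives the same number. By (6.5) and Weyl's eigenvalue inequality,
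$$\sum_{L\in\mathcal L_p}r_L(z)=\operatorname{rank}e'=\varrho p.\tag{6.6}$$
Since $0<\varrho<p$, this sum is less than $p^2$ and is not divisible by $p+1=|\mathcal L_p|$. Hence $L\mapsto r_L(z)$ is non-constant. We have defined a map
$$r:Z\to\Lambda_p.$$

**Step 5: $r$ is equivariant.** An element $h\in H_j$ acts on $V_j^k$ through its component $u\in Q_p$. This unitary normalises $\Gamma$ and commutes with $P$ and $e'$. Also $F_j(hz)=uF_j(z)u^*$. Thus $D(hz)=uD(z)u^*$, and
$$q_{uLu^{-1}}(hz)=uq_L(z)u^*.$$
So $r_{uLu^{-1}}(hz)=r_L(z)$.

**Step 6: $r$ is continuous.** Let $z_n\to z$ in $Z$. Fix $L\in\mathcal L_p$ and a block $a\le q_L(z)$.

The projection $a$ is a real polynomial in finitely many elements $w^*w$, where each $w$ is a word in the $s_j^\nu(z)$, the elements of $\Gamma$, and $P$. Evaluating the same expression at $z_n$ gives self-adjoint elements of $D(z_n)$ that converge to $a$. By functional calculus, there are projections $a_n\in D(z_n)$ with $a_n\to a$.

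For $\gamma\in\Gamma\setminus L$, the projections $a_n$ and $\gamma a_n\gamma^*$ lie in the commutative algebra $D(z_n)$, and their product tends to zero. So they are orthogonal for large $n$. Every block under $a_n$ then has stabiliser contained in $L$, and hence equal to $L$ by Step 3. Thus $a_n\le q_L(z_n)$.

In the same way, the projections $a_n$ obtained from distinct blocks $a$ are eventually orthogonal. So $q_L(z_n)$ dominates a projection that converges to $q_L(z)$. By the min–max principle applied to $e'q_L(z_n)e'$,
$$r_L(z_n)\ge r_L(z)\qquad\text{for large }n.$$
This holds for every $L$, and the sum in (6.6) is constant. Hence $r(z_n)=r(z)$ for large $n$.

So $r$ is a continuous $H_j$-map $Z\to\Lambda_p$. This contradicts Theorem 4.1(2). ∎

## 7. Proofs of Theorem A and Corollary B

**Lemma 7.1.** *Let $B$ be Morita equivalent to $A$. Let $d_0\in B$ be positive of norm one, and put $d=(d_0-\frac12)_+$. Then $\overline{dBd}$ is isomorphic to a nonzero hereditary subalgebra of some $M_n(A)$.*

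*Proof.* Write $B=\mathcal K(\mathcal E)$ for a Hilbert $A$-module $\mathcal E$. Approximating $d_0^{1/2}$ by a finite-rank operator gives $n$ and $x\in\mathcal K(A^n,\mathcal E)$ with $\|d_0-xx^*\|<1/2$. By [KR, Lemma 2.2], $d=bxx^*b^*$ for some $b\in B$.

Put $y=bx$. The polar decomposition of $y$ in the bidual of the linking algebra identifies the hereditary subalgebras generated by $yy^*=d$ and by $y^*y\in M_n(A)$. ∎

**Proof of Theorem A.** Suppose that $B\subset B(\ell^2(I))$ is generated by monomial operators and is Morita equivalent to $A$. Then $B$ is the closed span of its monomial elements.

Choose a monomial $s_0\in B$ of norm one. The operator $d=(s_0^*s_0-\frac12)_+$ is diagonal. So $B_0=\overline{dBd}$ is the closed span of monomial operators of the form $dsd$. By Lemma 7.1, we may identify $B_0$ with a nonzero hereditary subalgebra of $M_n(A)$.

Since $M_n(A)$ is simple and unital, there are $b\in(B_0)_+$ and $x_1,\dots,x_t\in M_n(A)$ with $\sum_ix_i^*bx_i=1$. Then
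$$e=\big(b^{1/2}x_ix_{i'}^*b^{1/2}\big)_{i,i'}$$
is a nonzero projection in the hereditary subalgebra $M_t(B_0)\subset M_{nt}(A)$. Hence $eM_{nt}(A)e\subset M_t(B_0)$.

The algebra $M_t(B_0)$ is exact. It acts faithfully on $\ell^2(I\times\{1,\dots,t\})$, where it is the closed span of its monomial elements. By Proposition 3.1, these elements form a locally tame set. This contradicts Theorem 6.1. ∎

**Proof of Corollary B.** The algebra $B$ is simple, so all its nonzero representations are faithful.

(1) Suppose that $B$ is such a completion of $C_c(G,\Sigma)$. For a unit $x$, the regular representation on $\ell^2(G_x)$ extends to a nonzero representation of $B$. Here we choose a unit vector in each fibre of the line bundle of the twist. Sections supported on bisections span a dense subspace of $B$, and they act by monomial operators. So $B$ is monomial, contrary to Theorem A.

(2) Let $D=C_0(X)\subset B$ be a regular maximal abelian subalgebra containing an approximate unit. Then $n^*n,nn^*\in D$ for every normaliser $n$. Choose $d\in D$ as in Lemma 7.1. The algebra $B_0=\overline{dBd}$ is separable, simple and Morita equivalent to $A$. It is the closed span of a countable $*$-semigroup $S$ of normalisers of $D$.

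For $n\in S$, let $X_n\subset X$ be the common zero set of the functions $[f,n]^*[f,n]\in D$, as $f$ ranges over $D$. By Baire's theorem, there is $x\in X$ with $d(x)>0$ that lies on the boundary of no $X_n$. Extend evaluation at $x$ to a state on $B$, and let $\xi$ be its GNS vector. Then $f\xi=f(x)\xi$ for $f\in D$.

For $n\in S$ and $f,g\in D$, we have
$$(n^*fn)(n^*gn)=(n^*fgn)(n^*n).$$
So if $n\xi\ne0$, its normalised vector state is multiplicative on $D$. Thus $n\xi$ is a joint eigenvector of $D$. There are two cases.

* If $x\notin X_n$, then $[f,n]\xi\ne0$ for some $f\in D$. So $n\xi$ and $\xi$ have different eigenvalues, and $n\xi\perp\xi$.
* If $x$ is interior to $X_n$, choose $f\in D$ supported in $X_n$ with $f(x)=1$. Then $nf$ commutes with $D$, so $nf\in D$. Hence $n\xi=nf\xi\in\mathbb C\xi$.

Now suppose that $n,n'\in S$ and $\langle n\xi,n'\xi\rangle\ne0$. Then $n'^*n\xi=\lambda\xi$ with $\lambda\ne0$. So $\lambda n'\xi=(n'n'^*)n\xi\in\mathbb Cn\xi$.

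The nonzero lines $\mathbb Cn\xi$ are therefore pairwise equal or orthogonal. They span $\overline{B_0\xi}$, which is nonzero because $d(x)>0$. Each element of $S$, and its adjoint, maps each of these lines into one of them. Choosing a unit vector in each line shows that $B_0$ is monomial, contrary to Theorem A.

(3) By [BGP2, Appendix], if the full or reduced twisted C\*-algebra of a locally compact Hausdorff groupoid with a continuous Haar system of full support is unital, then the groupoid is étale. The Haar system can then be replaced by counting measures without changing the algebra. Now apply (1).

(4) A unital $B$ is isomorphic to a corner $eM_k(A)e$. Let $S$ be an amenable group of unitaries generating $B$, so that $S$ spans a dense subspace.

Let $F\subset S$ be finite, and let $\rho$ be a finite-dimensional representation of $C^*(F)$. On the essential subspace of $\rho$, the set $\rho(F)$ and the scalars $\mathbb T$ generate an amenable group. This group is virtually solvable by (T). Taking the essential subspace and the null space, when nonzero, as blocks shows that $\rho(F)$ is tame. So $S$ is locally tame, contrary to Theorem 6.1. ∎
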